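\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\chih}{\hat\chi}
\newcommand{\chibh}{\hat{\underline{\chi}}}
\newcommand{\thb}{\underline{\theta}}
\newcommand{\ab}{\underline{\alpha}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Se}{\Sigma_{\mathrm{ext}}}
\newcommand{\sr}{\mathring{\sigma}}
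\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{Formation of every subextremal black hole\\ in the Einstein-Yang-Mills system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every subextremal black hole of the Einstein-Yang-Mills system with connected horizon forms in gravitational collapse, provided that its gauge bundle is trivial over the horizon. This condition is necessary, and it is automatic for $SU(N)$. The gauge group is any compact semisimple group, and no symmetry or smallness is assumed. More precisely, we construct smooth data on $\R^3$, lying outside the black hole region, whose development is exactly the prescribed exterior after a finite advanced time. This covers the coloured black holes and the full subextremal Kerr-Newman range. We also form a family of extremal Kerr-Newman black holes. The main step is a characteristic gluing theorem to infinite order, which joins a Minkowskian light cone to an arbitrary strictly stable marginally outer trapped sphere.
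\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks which black holes can be produced from regular initial data by the Einstein-Yang-Mills (E-Y-M) system in $3+1$ dimensions,
\begin{equation}\label{EYM}
\Ric_{\mu\nu}=\T_{\mu\nu}:=2\langle F_{\mu\lambda},F_\nu{}^{\lambda}\rangle-\tfrac12 g_{\mu\nu}\langle F_{\kappa\lambda},F^{\kappa\lambda}\rangle,\qquad D^\mu F_{\mu\nu}=0 .
\end{equation}
Here $F$ is the curvature of a connection $A$ on a principal $G$-bundle and $D$ is the gauge covariant derivative. The group $G$ is compact, connected and semisimple, and $\langle\ ,\ \rangle$ is any invariant inner product on its Lie algebra $\g\neq0$.

\subsection{Historical background}

Penrose's incompleteness theorem \cite{Pen} made trapped surfaces the accepted signal of gravitational collapse. Christodoulou \cite{Chr} proved that they can form in vacuum without symmetry. A trapped surface, however, does not identify the black hole that results. Li and Mei \cite{LM} combined Christodoulou's method with spacelike gluing and obtained collapse to a slowly rotating Kerr exterior.

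A way to prescribe the final state is offered by \emph{characteristic gluing}, introduced for the Einstein equations by Aretakis, Czimek and Rodnianski \cite{ACR}. One joins two solutions along a null hypersurface and matches their transverse derivatives. Near Minkowski space there are linear obstructions, which Czimek and Rodnianski \cite{CR} overcame by using quadratic effects of high-frequency data. Chru\'sciel, Cong and Gray \cite{CCG} treated any finite number of derivatives near static backgrounds.

For large data, Kehle and Unger formed Reissner-Nordstr\"om black holes, including extremal ones, from a spherically symmetric charged scalar field, with any finite regularity \cite{KU1}. They also formed very slowly rotating Kerr black holes in vacuum, gluing at order $C^2$, and asked which spheres can be glued in general \cite[Question 1]{KU2}. Recently Czimek \cite{Cz} achieved $C^2$ vacuum gluing to extremal Kerr. In each of these works the target is an explicit solution, or is close to one, and finitely many derivatives are matched.

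Our targets are described by a geometric condition only. Let $S$ be a closed connected oriented spacelike surface, with outgoing and ingoing future null normals $L,\Lb$, $g(L,\Lb)=-1$, and expansions $\theta,\thb$. Let $K$ be its Gauss curvature and $\epsilon$ its area form. Put $\omega(X)=-g(\nabla_XL,\Lb)$, $E=F(\Lb,L)$ and $F|_{TS}=B\epsilon$.

\begin{definition}\label{stable}
$S$ is a \emph{strictly stable marginally outer trapped surface} if $\theta=0$ and, for some normalization of $L$,
\begin{equation}\label{W}
W:=K-\dv\omega-|\omega|^2-|E|^2-|B|^2>0 .
\end{equation}
A stationary black hole is \emph{subextremal} if its event horizon is a Killing horizon with positive surface gravity and has a section with $\thb<0$.
\end{definition}

Replacing $L$ by $\lambda L$ replaces $W$ by $\lambda^{-1}(-\Delta-2\omega\cdot\nabla+W)\lambda$. This operator is the adjoint of the stability operator in the direction $-\Lb$, so \eqref{W} is the usual positivity of the principal eigenvalue \cite{AMS}. It forces $S$ to be a sphere. We check in Section \ref{eqs} that it holds on the horizon of a subextremal black hole.

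\subsection{Yang-Mills black holes}

The E-Y-M system has many more stationary states than the vacuum equations. After the solitons of Bartnik and McKinnon \cite{BM}, Bizo\'n \cite{Biz} and others found static \emph{coloured} black holes. Smoller, Wasserman and Yau \cite{SWY} proved that there are infinitely many for each horizon radius. Non-spherical and rotating examples are known numerically \cite{KK}. Kerr-Newman solutions are included through abelian subalgebras of $\g$.

Athanasiou, Mondal and Yau \cite{AMY} asked whether an E-Y-M black hole can be shown to form in evolution, preferably without symmetry. As a first step they proved the formation of trapped surfaces; see also \cite{AMY2}. Numerical work indicates that coloured and magnetic Reissner-Nordstr\"om black holes appear in finely tuned spherical collapse \cite{CHM,Rin}. To our knowledge, no black hole with Yang-Mills hair has been proved to form from regular data.

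\subsection{Main Results}

Let $(\M_1,g_1,A_1)$ be a smooth solution of \eqref{EYM}, called the \emph{target}.

\begin{theorem}[Gluing to infinite order]\label{main1}
Let $S\subset\M_1$ be a strictly stable marginally outer trapped surface over which the gauge bundle is trivial. Then there is a smooth pair $(g,A)$, defined near a truncated future light cone $C$ of $g$ with vertex $p$ and boundary $S$, such that:
\begin{enumerate}
\item $(g,A)$ satisfies \eqref{EYM} to infinite order on $C$;
\item $(g,A)$ is Minkowskian, with $F=0$, near $p$;
\item $(g,A)$ coincides with the target near $S$, and $L$ is tangent to $C$.
\end{enumerate}
If $\thb<0$ on $S$, then $C\setminus\{p\}$ is foliated by spheres with $\thb<0$.
\end{theorem}

\begin{theorem}[Formation of black holes]\label{main2}
Let $S$ be as in Theorem \ref{main1}. Let $\Se\cong S\times[0,\infty)$ be an asymptotically flat spacelike hypersurface of the target with inner boundary $S$, and let $\D$ be the maximal future development of $\Se\setminus S$. Then there are smooth asymptotically flat E-Y-M data on $\Sigma\cong\R^3$ whose maximal development $\M$ has the following properties.
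\begin{enumerate}
\item $\M$ contains $\Se$ and $\D$, with the metric and connection of the target.
\item $\Sigma\subset I^-(\D)$, and $\M\setminus I^-(\D)=J^+(p)$ for a point $p$ in the future of $\Sigma$.
\item Suppose that $\Se$ is foliated by spheres, starting with $S$, which have $\thb<0$ and, except for $S$, $\theta>0$. Then $\Sigma$ contains no closed trapped or antitrapped surface.
\end{enumerate}
\end{theorem}

Take the target to be a subextremal stationary black hole with connected horizon, and let $\Se$ run from the horizon to spatial infinity. Then $\D$ is the domain of outer communications to the future of $\Se$. So $\M$ has the future null infinity of the target, and its black hole region is $J^+(p)$, which does not meet the initial data. \emph{The black hole is born at $p$, and after a finite advanced time its exterior is exactly the prescribed one.}

Every bundle over $\R^3$ is trivial, so the hypothesis on the bundle is necessary. It always holds if $G$ is simply connected. For the coloured black holes and for Kerr-Newman, the coordinate spheres give the foliation required in part 3.

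The method also reaches some extremal black holes. Fix a non-trivial homomorphism $SU(2)\to G$. Let $t_1,t_2,t_3\in\g$ be the images of a basis with $[t_1,t_2]=t_3$ cyclically, and put $Q=|t_3|$. Einstein-Maxwell solutions of magnetic charge $Q$ become solutions of \eqref{EYM} when their field is multiplied by $t_3/Q$.

\begin{theorem}[Formation of extremal black holes]\label{main3}
The conclusions of Theorems \ref{main1} and \ref{main2} hold for a coordinate sphere on the horizon of the extremal Kerr-Newman solution of magnetic charge $Q$, provided that its electric charge and angular momentum are sufficiently small.
\end{theorem}

The proof treats the free data on $C$ as a control, and has three parts.

First, suitable small backgrounds make the linearized gluing problem elliptic at every order, which leaves finitely many obstructions at each order (Section \ref{s3}). Linearizing at a well chosen trajectory is the idea of Coron's return method \cite{Cor}. Quadratic interactions of high-frequency Yang-Mills waves then remove all obstructions beyond the first order (Section \ref{s4}). This step is in the spirit of \cite{CR} and of Agrachev and Sarychev \cite{AS}. The waves needed at order $j$ are small in $C^{j-1}$, which is why all orders can be matched at once.

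Second, at first order it suffices to solve the equations with an additional positive stress tensor (Section \ref{s5}). We remove that tensor by corrugations, following Nash \cite{Nash}. That high-frequency waves act as null dust is well known \cite{Bur,LR}.

Third, we construct such relaxed solutions (Section \ref{s6}). We deform a round sphere slowly into $S$ through stable configurations. Slow deformations of this kind appear in Mantoulidis and Schoen \cite{MS}, and a path of horizon metrics appears in \cite{Cz}. The remaining mismatch, which is large, is absorbed over many scales near the vertex. The passage from gluing to collapse (Section \ref{s7}) follows Kehle and Unger.

\section{Setup}

\subsection{Construction of the gauge}

Let $H=\{u=0\}$ be an outgoing null hypersurface, with affine parameter $v$ and sections $S_v\cong S$. We use Gaussian null coordinates \cite{MI}:
\begin{equation}\label{gauge}
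g=-2\,du\,dv+f\,dv^2+\gamma_{AB}(dx^A+b^Adv)(dx^B+b^Bdv),\qquad f=O(u^2),\quad b=O(u).
\end{equation}
For the connection we impose $A_u=0$ and $A_v=O(u)$. Every smooth solution can be put in this form near $S$, for any given normalization of $L$ on $S$. The null normals of the coordinate spheres are $\Lb=\partial_u$ and $L=\partial_v-b+\frac f2\partial_u$. Their second fundamental forms and the rotation form are
\[
\chi=\tfrac12\big(\partial_v\gamma-\mathcal L_b\gamma+\tfrac f2\partial_u\gamma\big),\qquad \chib=\tfrac12\partial_u\gamma,\qquad \omega_A=\tfrac12\gamma_{AB}\partial_ub^B .
\]
The traces of $\chi,\chib$ are $\theta,\thb$, and their trace-free parts are $\chih,\chibh$. We put $\alpha_A=F(L,\partial_A)$ and $\ab_A=F(\Lb,\partial_A)=\partial_uA_A$. A dot denotes $\partial_v$. On $H$ we have $\chi=\frac12\dot\gamma$, $\alpha=\dot A$ and $E=\partial_uA_v$. A \emph{boost} is a change $(u,v)\mapsto(u/\lambda,\lambda v)$ with $\lambda>0$ constant.

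Write $\gamma=r^2\sigma$, where $\sigma$ has a fixed area form of total area $4\pi$. The \emph{free data} on $H$ are
\[
q(v)=\big(\sigma_{AB}(v,\cdot),\,A_B(v,\cdot)\big).
\]

\subsection{The E-Y-M system expressed in this gauge}\label{eqs}

Set $(\xi\hot\zeta)_{AB}=\xi_A\zeta_B+\xi_B\zeta_A-(\xi\cdot\zeta)\gamma_{AB}$, with Lie algebra indices contracted. The following standard identities hold on $H$; see for instance \cite{GJ}.
\begin{align}
\Ric_{vv}&=-2\ddot r/r-|\chih|^2,\label{vv}\\
\Ric_{vA}&=r^{-2}\partial_v(r^2\omega_A)+\nabla^B\chi_{AB}-\nabla_A\theta,\label{vA}\\
\Ric_{AB}&=\big(2\partial_v\chib+\theta\chib+\thb\chi-2\chi\cdot\chib-2\chib\cdot\chi\big)_{AB}-2\nabla_{(A}\omega_{B)}-2\omega_A\omega_B+K\gamma_{AB}.\label{AB}
\end{align}
The corresponding components of $\T$ are
\begin{equation}\label{stress}
\T_{vv}=2|\alpha|^2,\qquad \T_{vA}=2\langle\alpha^B,F_{AB}\rangle-2\langle E,\alpha_A\rangle,\qquad \T_{AB}=-2(\alpha\hot\ab)_{AB}+(|E|^2+|B|^2)\gamma_{AB}.
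\end{equation}
The Yang-Mills equations tangent to $H$ are
\begin{align}
\partial_v(r^2E)&=-r^2D^A\alpha_A,\label{Gauss}\\
2\partial_v\ab_B&=2(\chih\cdot\ab)_B+2(\chibh\cdot\alpha)_B+(D_B+2\omega_B)E+(D^A+2\omega^A)F_{AB}.\label{YM}
\end{align}
Taking the trace of \eqref{AB} gives
\begin{equation}\label{trace}
\tfrac12\gamma^{AB}(\Ric-\T)_{AB}=r^{-2}\partial_v(r^2\thb)+W .
\end{equation}

On a Killing horizon with surface gravity $\kappa>0$ and Killing parameter $t$, the function $v=e^{\kappa t}$ is affine and $r^2\thb/v$ is independent of $v$. Thus \eqref{trace} gives $W=-\thb/v$, and a section with $\thb<0$ is strictly stable.

The hypersurfaces $\{v=\text{const}\}$ are null too, with affine parameter $u$. Hence \eqref{vv}--\eqref{YM} hold for \emph{all} $u$ after the exchanges
\begin{equation}\label{conj}
L\leftrightarrow\Lb,\quad \partial_v\to\partial_u,\quad \chi\leftrightarrow\chib,\quad\alpha\leftrightarrow\ab,\quad\omega\to-\omega,\quad E\to-E .
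\end{equation}
The remaining component $\Ric(\Lb,L)$ is $-\frac12\partial_u^2f$ plus a linear combination of $\partial_u\theta$, $\chi^{AB}\chib_{AB}$, $\dv\omega$ and $|\omega|^2$. Also $\T(\Lb,L)=|E|^2+|B|^2$.

\subsection{The transport hierarchy and its weights}

For $j\geq1$, let $X_j$ be the pair formed on $H$ by the trace-free part of $\frac12\partial_u^j\gamma$ and by $\partial_u^jA_B$. Thus $X_1=(\chibh,\ab)$. The \emph{state of order $k$} on $S_v$ is
\[
Z=(r,\dot r,\omega,E,\thb,X_1,\dots,X_k).
\]
We assign weights $w$, additive in products, as follows.
\begin{center}
\begin{tabular}{c||c|c|c|c}
 & $q,\ r,\ \partial_v$ & $\omega,\ E,\ \partial_A,\ [\ ,\ ]$ & $\thb,\ \partial_u$ & $X_j$\\ \hline
$w$ & $0$ & $1$ & $2$ & $2j$
\end{tabular}
\end{center}

\begin{proposition}\label{hier}
Smooth free data, and a smooth state of infinite order on one section, determine a unique solution of \eqref{EYM} of the form \eqref{gauge} in formal power series in $u$, for as long as $r>0$. The state of each order obeys a closed system of transport equations. The right-hand side of the equation for a component $z$ is a homogeneous polynomial of weight $w(z)$, whose coefficients are smooth functions of quantities of weight zero.
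\end{proposition}

\begin{proof}
At first order the system is \eqref{vv}--\eqref{YM}, with $\Ric=\T$. It is solved successively for $r$, $E$, $\omega$, $\thb$ and $X_1$, and each equation after the first is linear in its unknown.

Let $j\geq 2$ and use the equations in the form \eqref{conj}. Apply $\partial_u^{j-2}$ at $u=0$ to the $\Lb\Lb$, $\Lb A$ and $\Lb L$ Einstein equations and to the $\Lb$ Yang-Mills equation. This expresses $\tr\partial_u^j\gamma$, $\partial_u^jb$, $\partial_u^jf$ and $\partial_u^jA_v$ in terms of lower orders. Next apply $\partial_u^{j-1}$ to the trace-free $AB$ Einstein equation and to the angular Yang-Mills equation. Since $b,A_v=O(u)$ and $f=O(u^2)$, this gives a linear transport equation for $X_j$. The $v$-derivatives of lower orders are eliminated using their own equations.

The unused equations hold at $u=0$. The identity $D^\mu D^\nu F_{\mu\nu}=0$ gives a homogeneous linear ODE in $u$ for the $L$ Yang-Mills equation. The contracted Bianchi identity then gives such ODEs, in turn, for the angular trace, the $LA$ component and the $LL$ component of $\Ric-\T$. So all of these vanish to infinite order.

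Finally, put $x=h\tilde x$, $u=h^2\tilde u$, $g=h^2\tilde g$ and $A=h\tilde A$. This preserves the form \eqref{gauge}, multiplies $z$ by $h^{w(z)}$, and preserves \eqref{EYM} if the bracket is multiplied by $h$. This proves the homogeneity.
\end{proof}

\subsection{Norms and the endpoint map}

Let $\B_k$ be the space of states of order $k$ in which each component $z$ lies in the H\"older space $C^{2k-w(z),1/2}(S)$. A \emph{control} on $[v_a,v_b]$ is a smooth change $c$ of $A_B$, compactly supported in $(v_a,v_b)\times S$. We keep $\sigma$ fixed. The \emph{endpoint map} $\Phi(Z,c)$ gives the state at $v_b$ in terms of the state $Z$ at $v_a$.

By Proposition \ref{hier}, the transport system is a smooth ODE in $\B_k$. Fix finitely many profiles $\psi_i\in C_c^\infty(v_a,v_b)$ and let $c=\sum\psi_i(v)c_i(x)$. Then $\Phi$ is a smooth $\B_k$-valued function of $Z\in\B_k$ and $c_i\in C^{2k,1/2}(S)$, so \emph{no derivatives are lost}. Moreover $\Phi$ is local in $x$. Its component of weight $w$ is a nonlinear differential operator of order $w$ in the $c_i$.

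\section{Elliptic theory for the endpoint map}\label{s3}

\subsection{The symbol}

Fix a background solution and $x_0\in S$. By homogeneity, the coefficients of the highest-order terms of the linearized equations have weight zero. They are therefore unchanged if we set the bracket to zero and replace the background by the plane wave
\begin{equation}\label{plane}
-2\,du\,dv+\gamma_{AB}(v,x_0)dx^Adx^B,\qquad A_B(v,x_0)dx^B,\qquad x\in\R^2 .
\end{equation}
We call this the \emph{frozen system}; it is the Penrose limit \cite{Pen2} along the generator. Let $\Lambda(x_0,\xi)a$ be the amplitude of the final state that the linearized frozen system produces from zero initial state and the control $a(v)e^{i\xi\cdot x}$. This is the principal symbol of $D_c\Phi$ in the sense of Douglis and Nirenberg \cite{DN}.

We say that the data are \emph{elliptic of order $k$} if $\Lambda(x_0,\xi)$ is onto the states of order $k$, for all $x_0$ and all $\xi\ne0$. By compactness, finitely many profiles then suffice, and ellipticity persists under small perturbations. Data which are elliptic on a subinterval are elliptic.

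Let $\tau_1,\dots,\tau_n$ be an orthonormal basis of $\g$; note that $n\geq3$. Fix one-forms $\nu_1,\nu_2,\nu_3$ on $S$ with no common zero.

\begin{definition}
An interval is a \emph{block} if, for each $i=1,2,3$, it contains:
\begin{itemize}
\item[(B1)] a subinterval on which $\chih\ne0$ wherever $\nu_i\neq0$;
\item[(B2)] a subinterval on which $\dot\sigma=0$ and $\dot A$ is a non-zero constant multiple of $(\tau_1+v\tau_2)\nu_i$;
\item[(B3)] $n$ consecutive subintervals, on the $a$-th of which $\dot\sigma=0$ and $\dot A=\psi_a(v)\tau_a\nu_i$. Here $\psi_a\geq0$ is not identically zero and is supported in the interior, and $\int|\alpha|\,dv<\pi$ on each generator.
\end{itemize}
\end{definition}

A block can be inserted in any interval of constant free data by a compactly supported change which is as small as we like in any $C^m$.

\subsection{Two explicit computations}

Consider the frozen system on the $a$-th interval of (B3), at a point where $\nu=\nu_i\ne0$. Indices of $\dot A,\nu,\xi,e,\Psi,z$ are contracted with $\sigma$.

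\emph{Test fields.} Let $e$ be a unit covector orthogonal to $\xi$, and let $ds=|\xi|^2dv/(2r^2)$. Suppose that $\tau\in\g$ is orthogonal to $\dot A$ on the interval under consideration. Then the cross terms in $\T$ vanish, and by \eqref{Gauss}--\eqref{YM}
\begin{equation}\label{test}
\delta A=\phi(u,v)\,e^{i\xi\cdot x}\,\tau e,\qquad \partial_s\partial_u\phi=-\phi,
\end{equation}
solves the linearized equations with $\delta g=0$ and $\delta E=0$. We write $\phi_m=\partial_u^m\phi$, so that $\partial_s\phi_{m+1}=-\phi_m$.

\emph{Mixing.} Write $\delta X_j=(r\Psi,z)$. For perturbations independent of $x$, the linearizations of \eqref{AB} and \eqref{YM} give
\begin{equation}\label{mix}
\dot\Psi=-r^{-1}\dot A\hot z,\qquad \dot z=r^{-1}\Psi\cdot\dot A .
\end{equation}
For $j=1$ this is immediate. By \eqref{conj} the same equations hold for all $u$, because $f$, $b$ and $A_v$ enter only quadratically or through $x$-derivatives. Differentiating in $u$ gives \eqref{mix} for every $j$. By homogeneity, \eqref{mix} also holds for $\xi\neq0$ when the control and all earlier components of the state vanish.

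Identify the $\tau_a$-component $z_a$ of $z$ with the trace-free tensor $(\nu/|\nu|)\hot z_a$, and put $\dot\Theta=|\alpha|$. Then \eqref{mix} and \eqref{vv} become
\begin{equation}\label{rot}
\dot\Psi=-\dot\Theta z_a,\qquad\dot z_a=\dot\Theta\Psi,\qquad \dot z_b=0\ \ (b\neq a),\qquad \ddot r=-\dot\Theta^2r .
\end{equation}
So the background rotates gravitational and Yang-Mills waves into each other. This is the Gertsenshtein effect \cite{Ger}.

\begin{proposition}\label{elliptic}
A block is elliptic of every order.
\end{proposition}

\begin{proof}
Order the components as $E$; $(r,\dot r,\omega,\thb)$; $X_1$; $X_2$; and so on. The system is triangular in these groups. It therefore suffices to produce, on some subinterval, an arbitrary value of each group while leaving the earlier groups zero. Choose $i$ with $\nu_i(x_0)\neq0$.

For a control supported in (B1), \eqref{Gauss} gives $r^2\delta E=i\int\xi_A\,\partial_v\sigma^{AB}\,a_B\,dv$. A non-zero trace-free symmetric $2\times2$ matrix is invertible, so $\delta E$ is arbitrary.

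For a control supported in (B2) we have $r^2\delta E=-i\xi\cdot a$, which vanishes at the end. Put
\[
m_0=\langle\dot A,\dot a\rangle,\qquad m_1=\langle\dot A,a\rangle,\qquad m_2=\epsilon^{AB}\langle\dot A_A,a_B\rangle .
\]
Since $\dot A$, ${}^*\!\dot A$ and $\ddot A$ are linearly independent and $m_0=\dot m_1-\langle\ddot A,a\rangle$, these are three arbitrary compactly supported functions. Equations \eqref{vv}, \eqref{vA} and \eqref{trace} read
\begin{gather*}
\delta\ddot r=r^{-2}|\dot A|^2\delta r-2m_0/r,\qquad
\partial_v(r^2\delta\omega_A)=\tfrac i2r^2\xi_A\delta\theta+2i(m_1\xi_A+m_2\epsilon_{AB}\xi^B),\\
\partial_v(r^2\delta\thb)=-|\xi|^2\delta r/r+i\xi\cdot\delta\omega .
\end{gather*}
We choose $m_0$ to prescribe the final $(\delta r,\delta\dot r)$. We then choose $m_1,m_2$ to prescribe both the final $\delta\omega$ and $\int\xi\cdot\delta\omega\,dv$, and hence the final $\delta\thb$.

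For $X_j$, use \eqref{test} in a part of (B3) where $\dot A=0$, so that $\tau$ is arbitrary. Take $\phi_m=(-\partial_s)^{j-1-m}y$ at $u=0$ for $m<j$, where $y$ has compact support and $\int y\,ds\neq0$. Afterwards all earlier components vanish, and $z$ is a non-zero multiple of $\tau e$. The Hodge dual of this Maxwell field gives the other polarization. Thus every $(0,z)$ is produced, both before and after the pulse $\psi_a$. The pulse rotates by an angle in $(0,\pi)$, so every $(\Psi,z)$ is produced.
\end{proof}

\subsection{From approximate to exact matching}

A \emph{covector} is a smooth section of the dual of the bundle of states; it acts by integration over $S$.

\begin{proposition}\label{exact}
Let data on $[v_a,v_b]$ be elliptic of order $k$ and carry the smooth state $Z_a$ to $Z_b$. Let $V$ be a finite-dimensional space of smooth variations of $Z_a$. Suppose that no non-zero covector annihilates both $D_Z\Phi(V)$ and the range of $D_c\Phi$. Let $Z^N(t)$ be smooth families of smooth states, defined on a ball about $0\in V$, which converge to $Z_a+t$ in $C^1$ as maps into $\B_k$.

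Then for large $N$ there are $t_N\to0$ and smooth controls $c_N\to0$ in $C^{2k}$ with
\[
\Phi(Z^N(t_N),c_N)=Z_b .
\]
The new data are elliptic of order $k$, and no non-zero covector annihilates the derivative of $\Phi(Z^N(t),c)$ in $(t,c)$ at $(t_N,c_N)$.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be $D_c\Phi$ restricted to finitely many profiles, chosen so that its symbol is onto. Then
\[
\mathcal P\mathcal P^*:\ \bigoplus_z C^{2k+w(z),1/2}\longrightarrow\B_k
\]
is a formally self-adjoint Douglis-Nirenberg elliptic operator. Its range is the annihilator of $\ker\mathcal P^*$, which is a finite-dimensional space of smooth sections. By hypothesis there is therefore a finite-dimensional space $V'$ of smooth controls such that
\[
(t,y,c')\longmapsto\Phi(Z_a+t,\ \mathcal P^*y+c'),\qquad c'\in V',
\]
is a submersion at the origin. The maps with $Z^N(t)$ in place of $Z_a+t$ converge to it in $C^1$ near the origin. The implicit function theorem gives solutions $(t_N,y_N,c_N')\to0$ at which these maps are still submersions.

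With $t_N$ and $c'_N$ fixed, $y_N$ solves a nonlinear system of differential equations on $S$ with smooth coefficients. The symbol of its linearization is close to that of $\mathcal P\mathcal P^*$, so the system is elliptic. Schauder estimates \cite{DN}, applied to difference quotients, show that $y_N$ is smooth. Put $c_N=\mathcal P^*y_N+c_N'$.
\end{proof}

We call data \emph{regular of order $k$} if they are elliptic of order $k$ and the hypothesis of Proposition \ref{exact} holds with $V=0$.

\section{Control of the top-order transverse derivatives}\label{s4}

In this section we fix a block and an order $j\geq2$. The initial state is fixed, and $\Phi(c)$ denotes the state of order $j$ at the end of the block.

\subsection{Quadratic interactions in the frozen system}

Fix $x_0$ and choose $i$ with $\nu_i(x_0)\neq0$. A \emph{probe} is the real part of a test field \eqref{test} on the $a$-th interval of (B3), with $\tau=\tau_b$ for some $b\ne a$ and
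\[
\phi_m|_{u=0}=(-\partial_s)^{j-m}y\qquad(0\le m\le j),
\]
where $y$ is real and compactly supported in that interval. A probe has no linear effect on the final state of order $j$. Its \emph{output} is the average over $x$ of its second-order effect on the final value of $X_j$.

\begin{lemma}\label{span}
Every value of $X_j$ at $x_0$ is a linear combination of outputs with non-negative coefficients.
\end{lemma}

\begin{proof}
Otherwise some non-zero linear functional is non-negative on all outputs. Transport it backwards with the adjoint of the $x$-independent linearized system. By homogeneity, this system does not couple $X_j$ to the other components. Since \eqref{rot} is skew, on (B3) the functional is represented by a solution $(P,p)$ of \eqref{rot}.

A probe does not change the metric at first order. By \eqref{stress}, its averaged second-order effect thus obeys \eqref{mix} with the source $-(2r)^{-1}\partial_u^{j-1}(\partial_v\phi\,\partial_u\phi)\,e\hot e$ in the equation for $\Psi$. The value of the functional on the output is
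\[
-\int\ell\,\partial_u^{j-1}(\partial_s\phi\,\partial_u\phi)\,ds,\qquad \ell=\frac{\langle P,e\hot e\rangle}{2r}.
\]
From \eqref{test} we get
\[
\partial_u(\phi_m^2)=-\partial_s(\phi_{m+1}^2),\qquad \partial_s\phi\,\partial_u\phi=\phi^2+\tfrac12\partial_s\partial_u(\phi^2).
\]
Hence at $u=0$
\[
\partial_u^{j-1}(\partial_s\phi\,\partial_u\phi)=(-\partial_s)^{j-1}\big(y_s^2-\tfrac12(y^2)_{ss}\big)=-(-\partial_s)^{j-1}(y\,y_{ss}),
\]
and the value of the functional is $\int(\partial_s^{j-1}\ell)\,y\,y_{ss}\,ds$. Rotating $\xi$ and $e$ by a right angle reverses its sign, so it vanishes for all $y$ and $e$. Rapidly oscillating $y$ show that $\partial_s^{j-1}\ell=0$. Thus $P/r$ is a polynomial in $s$ on the whole interval.

Before the pulse, $P$ is constant and $r$ is affine in $v$, so $P/r$ is affine in $s$. Being a polynomial, it is affine throughout. By \eqref{rot} this means
\[
0=\partial_v\big(r^2\partial_v(P/r)\big)=r\ddot P-\ddot rP=-r\ddot\Theta\,p_a .
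\]
There is an open set on which $\dot\Theta\ddot\Theta\neq0$. On it $p_a=0$, and so $P=0$ as well. Hence $P=p_a=0$ on the $a$-th interval. This holds for every $a$, the intervals are consecutive, and $p_a$ is constant on the other ones. So $(P,p)=0$, a contradiction.
\end{proof}

\subsection{Approximate control at top order}

\begin{proposition}\label{top}
Let $Y(t)$ be a smooth family of smooth variations of $X_j$, with $t$ in a closed finite-dimensional ball. There are controls $c_h(t)$, smooth in $t$ and supported in the block, such that as $h\to0$
\[
\Phi(c_h(t))\longrightarrow\Phi(0)+Y(t)\quad\text{in $C^1$ as maps into $\B_j$.}
\]
Moreover $c_h(t)\to0$ in $C^{j-1}$, and the changes in $r$ and $\thb$ tend to zero uniformly on the block.
\end{proposition}

\begin{proof}
\emph{Decomposition of $Y$.} By Lemma \ref{span}, finitely many outputs $O_i$ positively span the fibre at $x_0$. Choose functions $\varphi_i$ near $x_0$ whose differentials at $x_0$ are the corresponding frequencies. Keeping $y$ fixed as a function of $v$, we obtain probes $a_i(v,x)$ of frequency $d\varphi_i(x)$, with outputs $O_i(x)$.

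Near $x_0$ there are smooth $y_i(t,x)$ and $n_i(x)>0$ with $Y=\sum y_iO_i$ and $\sum n_iO_i=0$. Adding a large multiple of $n_i$ makes $y_i$ positive. A partition of unity by squares now gives a finite sum
\[
Y(t,x)=\sum_i\lambda_i(t,x)^2O_i(x),
\]
with $\lambda_i$ smooth and supported where $\varphi_i$ is defined and $d\varphi_i\neq0$. Multiplying $\varphi_i$ by a constant multiplies $O_i$ by a positive constant. So we may assume that $d\varphi_i\pm d\varphi_l\ne0$ on the common support of $\lambda_i$ and $\lambda_l$, for $i\neq l$.

\emph{Uniform expansion.} Define
\[
\|Z\|_h=\sum_z\ \sum_{m\le 2j+1-w(z)}h^{w(z)+m}\|\nabla^mz\|_{L^\infty(S)} .
\]
Measure controls in the same way, with weight zero and a fixed finite number of $v$-derivatives. When written in terms of $h^{w(z)}z$, $h\nabla$ and $h[\ ,\ ]$, the transport equations have coefficients bounded independently of $h$. Consequently
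\begin{equation}\label{Taylor}
\|\Phi(c)-\Phi(0)-\Phi'c-\tfrac12\Phi''(c,c)\|_h\lesssim\|c\|_h^3,
\end{equation}
and $\Phi',\Phi''$ are uniformly bounded in these norms. By interpolation,
\begin{equation}\label{interp}
\|Z\|_{\B_j}\lesssim h^{-2j-1/2}\|Z\|_h .
\end{equation}
The operators $\Phi'$ and $\Phi''$ are differential in $x$. Applied to controls $e^{i\varphi/h}a$, they give weighted components $h^{w(z)}z$ which are exponentials times polynomials in $h$. The leading terms are computed by the frozen system.

\emph{Choice of the control.} The probe $a_i$ lies in the kernel of $\Lambda(x,d\varphi_i)$, and this symbol has a smooth right inverse by Proposition \ref{elliptic}. We can therefore choose amplitudes $a_{i,1},\dots,a_{i,j}$ successively so that
\[
c_1=\sum_i\operatorname{Re}\Big(e^{i\varphi_i/h}\big(\lambda_ia_i+ha_{i,1}+\dots+h^ja_{i,j}\big)\Big)
\]
satisfies $\|\Phi'c_1\|_h=O(h^{j+1})$.

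Up to $O(h)$ in $\|\cdot\|_h$, the term $\frac12\Phi''(c_1,c_1)$ has a non-oscillating part and parts with phases $\pm2\varphi_i$ and $\pm\varphi_i\pm\varphi_l$. These phases have non-zero differentials. Using the right inverse again, we find $c_2=O(1)$ such that $\Phi'c_2$ cancels the oscillating parts up to $O(h)$.

Put $c_h=h^jc_1+h^{2j}c_2$. By \eqref{Taylor}, $\Phi(c_h)-\Phi(0)$ is a non-oscillating term plus an error $O(h^{2j+1})$ in $\|\cdot\|_h$. The component of weight $w$ of the non-oscillating term is $h^{2j-w}$ times a fixed smooth section, and for $w=2j$ it equals $\sum\lambda_i^2O_i=Y$. By \eqref{interp} the error is $O(h^{1/2})$ in $\B_j$. All of this holds after differentiation in $t$.

Finally, $\|c_h\|_{C^{j-1}}=O(h)$. Probes have no gravitational part at leading order, so inside the block the changes in $r$ and $h^2\thb$ are $O(h^{j+1})$. Since $j\geq2$, the last assertion follows.
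\end{proof}

\section{Subsolutions and gluing to infinite order}\label{s5}

\subsection{Subsolutions}

\begin{definition}
A \emph{subsolution} consists of smooth free data, constant near both endpoints, and a continuous first-order state, piecewise smooth in $v$, with two properties. The Yang-Mills equations \eqref{Gauss}--\eqref{YM} hold. The symmetric tensor
\[
\E=(\Ric-\T)|_{TH},
\]
defined by \eqref{vv}--\eqref{stress}, is positive definite on each closed piece.
\end{definition}

Given $\E$, the free data and the initial state, the first-order state is determined by the \emph{relaxed system}, in which $\Ric=\T$ is replaced by $\Ric=\T+\E$.

\begin{proposition}\label{Nash}
Consider a smooth family of subsolutions, parametrized by $t$ in a small finite-dimensional ball. There are controls, smooth in $t$, for which the exact solutions with the same initial states approximate the subsolutions arbitrarily well in the following sense. The final states are close in $C^\infty$ in $(t,x)$, and $r$ and $\thb$ are uniformly close on all of $H$.
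\end{proposition}

\begin{proof}
Multiply $\E$ by the square of a cutoff in $v$ which vanishes near the endpoints of the pieces. This changes the solution of the relaxed system as little as we like. By Nash's decomposition of a positive definite tensor \cite{Nash}, we then have a finite sum
\[
\E=\sum_i\lambda_i^2\,d\varphi_i\otimes d\varphi_i .
\]
Here $\lambda_i(t,v,x)$ is smooth and compactly supported in a chart, in which $\varphi_i(v,x)$ is linear. Perturbing the linear forms, we may assume that $\dot\varphi_i\neq0$ and $d_x\varphi_i\neq0$. We remove the terms one at a time, keeping the others as a fixed source.

Consider one term $\lambda^2d\varphi\otimes d\varphi$. Let $\xi=d_x\varphi$, let $e$ be a $\sigma$-unit one-form orthogonal to $\xi$, and let $r$ be the radius in the current solution. Delete the term from $\E$, and replace $A$ by
\[
A+N^{-1}r\lambda\,\tau_1e\,\sin(N\varphi).
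\]
The new solution has an expansion $\sum_{m\ge0}N^{-m}Z_m(t,v,x,N\varphi)$ with periodic coefficients. Indeed, since $\dot\varphi\neq0$, at each order the oscillating part is found by integration in the phase, and the mean is found from a transport equation. The oscillating parts vanish outside the support of $\lambda$. Gr\"onwall's inequality along the generators, used in the triangular order of Proposition \ref{hier}, justifies the expansion with any number of derivatives.

We compute the leading terms. The oscillating part of $r$ is $O(N^{-2})$. Those of $\dot r$, $\omega$ and $\chib$ are $O(N^{-1})$, and so is that of $E$, because $\xi\cdot e=0$. The oscillating parts of order one in $\alpha$, $F_{AB}$ and, by \eqref{YM}, $\ab$ are $r\lambda\tau_1\cos(N\varphi)$ times
\[
\dot\varphi\,e_A,\qquad \xi_Ae_B-\xi_Be_A,\qquad \frac{|\xi|_\gamma^2}{2\dot\varphi}\,e_A
\]
respectively. The terms linear in oscillating quantities have mean zero. Products of two oscillations of order one occur only in $\T$. Using $\sigma-e\otimes e=\xi\otimes\xi/|\xi|_\sigma^2$ in \eqref{stress}, we find that their means are
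\[
\lambda^2\dot\varphi^2,\qquad\lambda^2\dot\varphi\,\xi_A,\qquad\lambda^2\xi_A\xi_B .
\]
This is exactly the deleted term. So the mean of $Z_0$ is the previous solution, and a large $N$ gives the required approximation.
\end{proof}

\subsection{The gluing argument}

\begin{definition}
A value $q$ of the free data, together with a first-order state $Z$, is \emph{accessible} if the following holds. Every $(q',Z')$ in a $C^\infty$ neighbourhood is the final value of a subsolution which starts at a fixed round Minkowskian sphere. The subsolution depends smoothly on $(q',Z')$, its $\sigma$ depends only on $q'$, and it has $\thb<0$ everywhere if $\thb<0$ in $Z$.
\end{definition}

\begin{proposition}\label{glue}
The conclusion of Theorem \ref{main1} holds for every sphere $S$ of the target whose data $(q_S,Z_S)$ are accessible.
\end{proposition}

\begin{proof}
\emph{Preparation.} Let $S=S_{v_S}$. On a short interval $[v_+,v_S]$, cut off the free data of the target so that they are unchanged near $v_S$ and equal to $q_S$ near $v_+$. Precede this by a short and small block $[v_*,v_+]$, with data $q_S$ near its endpoints. Solving backwards from $S$ gives a state $Z^+$ of infinite order at $v_+$ and a first-order state $Z_*$ at $v_*$.

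The first-order equations contain only one $v$-derivative of $q$, which stays bounded as the intervals shrink. So $Z_*$ is as close to $Z_S$ in $C^\infty$ as we like. It remains to steer the Minkowskian state to $Z^+$.

\emph{First order.} By Proposition \ref{elliptic} the block is elliptic, so the covectors which annihilate its controls form a finite-dimensional space. The linearized flow is invertible. Hence some finite-dimensional $V$ satisfies the hypothesis of Proposition \ref{exact} with $k=1$.

Accessibility gives subsolutions on an interval $[v_-,v_*]$ which end at $Z_*+t$, for small $t\in V$. Proposition \ref{Nash} turns them into exact solutions whose final states converge to $Z_*+t$. Proposition \ref{exact} then gives data $q_1$ on $[v_-,v_+]$ which reach $Z^+$ at first order. These data are regular of order one, because variations of $t$ are themselves controls. They are Minkowskian on some interval $[v_-,v_1]$.

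\emph{Induction.} Fix $v_1>v_2>\cdots$ with limit greater than $v_-$. Suppose that $q_k$ is Minkowskian on $[v_-,v_k]$, reaches $Z^+$ at order $k$, and is regular of order $k$ on $[v_k,v_+]$. Insert two small blocks $I$ and $J$ in $(v_{k+1},v_k)$, with $J$ starting where $I$ ends. By Proposition \ref{exact} with $V=0$, a small control in $(v_k,v_+)$ restores the matching at order $k$ and preserves regularity.

Let $J'$ be the interval from the start of $J$ to $v_+$. It contains the block $J$, so it is elliptic of order $k+1$. Transport $Z^+$ backwards across $J'$ at order $k+1$. The result differs from the actual state at the end of $I$ only in $X_{k+1}$, by a smooth section $Y$.

The flow acts invertibly on variations of $X_{k+1}$ alone. A covector which annihilates these variations and all controls in $J'$ is thus a covector of order $k$, and it vanishes by regularity. So a finite-dimensional space $V$ of variations of $X_{k+1}$ satisfies the hypothesis of Proposition \ref{exact} on $J'$.

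Apply Proposition \ref{top} in $I$, with $j=k+1$ and $Y(t)=Y+t$ for $t\in V$. Then apply Proposition \ref{exact} on $J'$. We obtain data $q_{k+1}$ which satisfy the induction hypothesis. Every change can be made arbitrarily small in $C^k$, so we may arrange
\[
\|q_{k+1}-q_k\|_{C^k}\le2^{-k}.
\]
We also make the changes in $r$ and $\thb$ so small that their sums preserve $r>0$ and, where it is claimed, $\thb<0$.

\emph{The limit.} The $q_k$ converge in $C^\infty$. By continuity of the endpoint maps, the limit reaches $Z^+$ at every order. By Proposition \ref{hier}, the resulting formal solution is Minkowskian near $v_-$ and is the Taylor series of the target near $v_S$. We attach the tip of the Minkowskian cone and apply Borel's lemma.
\end{proof}

\section{Construction of subsolutions}\label{s6}

\subsection{The region near the vertex}

We call data on a sphere \emph{round} if $\gamma$ is round, $\omega$, $A$ and $E$ vanish, $\theta$ is a positive constant, and $-r^2\theta\thb<1$. The function $\thb$ need not be constant, and there is no condition on $X_1$.

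\begin{lemma}\label{vertex}
All round data, with $X_1$ of any size, are the final value of a subsolution which starts at a round Minkowskian sphere. It has $\thb<0$ if the final data do. Nearby values of $X_1$ are reached by a smooth family of such subsolutions, with the same $\sigma$ and the same initial sphere.
\end{lemma}

\begin{proof}
Write $\gamma=R^2\sr$ and boost so that $\theta=2$. Then $m_+:=-R^2\thb<\frac12$. For small $\varepsilon>0$, put
\[
\kappa=1-\varepsilon^{3/2},\qquad v_-=e^{-(n+3)/\varepsilon},\qquad r=R(v/\kappa)^\kappa,\qquad v\in[v_-,\kappa].
\]
Then $r=Rv(1+o(1))$ uniformly, and $r,\theta$ have the required values at $v=\kappa$. Take $\sigma=\sr$ and $\omega=0$. Let $m=-r^2\thb$ be affine in $v$, running from the Minkowskian value $r/\dot r=v_-/\kappa$ to $m_+$. For small $\varepsilon$ we have $\dot m<\frac23$.

Let $\beta_0$ be a cutoff equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $1\le a\le n$, let $\beta_a\geq0$ have integral one and support in $(-a-2,-a-1)$. With $\chibh_+$ the required final value, set
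\[
\chibh=\frac rR\,\beta_0(\varepsilon\log v)\,\chibh_+,\qquad A=\varepsilon v\sum_{a=1}^n\beta_a(\varepsilon\log v)\,\tau_a\zeta_a,
\]
where the one-forms $\zeta_a$ are still to be chosen.

The supports are disjoint, so all brackets vanish and $\chibh\cdot\alpha=0$. With $d^*$ the codifferential of $\sr$, the equations \eqref{Gauss}--\eqref{YM} with zero initial data give exactly
\[
r^2E=d^*A,\qquad 2\partial_v\ab=r^{-2}(dd^*-d^*d)A .
\]
The square of $dd^*-d^*d$ is the square of the Hodge Laplacian, so this operator is invertible on one-forms on the sphere. Moreover
\[
\int\varepsilon v\,r^{-2}\beta_a(\varepsilon\log v)\,dv\longrightarrow R^{-2}.
\]
Hence the required final $\ab$ is obtained with $\zeta_a$ which depend linearly on it and stay bounded in $C^\infty$ as $\varepsilon\to0$.

In $\sr$-norms we have $\alpha=O(\varepsilon)$ and $\ab=O(1)$, while $rE$ and $rB$ are $O(\varepsilon)$. The trace-free part of \eqref{AB} is $2r\partial_v(\chibh/r)=O(\varepsilon)$. Therefore
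\[
v^2\E_{vv}=2\kappa\varepsilon^{3/2}+O(\varepsilon^2),\qquad v\,\E_{vA}=O(\varepsilon^2),\qquad \E_{AB}=(1-\dot m)\sr_{AB}+O(\varepsilon).
\]
This is positive definite for small $\varepsilon$, and it remains so for nearby $X_1$.
\end{proof}

\subsection{Paths of stable configurations}

Fix an area form on the sphere. Let $\mathcal S$ be the set of $Y=(\gamma,\omega,A,E)$, on the trivial bundle and with this area form, for which $W>0$.

\begin{lemma}\label{path}
Let $Y\in\mathcal S$. In a suitable trivialization there is a smooth path in $\mathcal S$, constant near its endpoints, which runs from a point $(\gamma_{\mathrm{round}},0,0,0)$ to $Y$ and satisfies the Gauss law \eqref{Gauss}. The path can be varied smoothly, with $\gamma$, $\omega$ and the endpoints of $A$ fixed, so as to produce any small change of the final $E$.
\end{lemma}

\begin{proof}
We first ignore the Gauss law and deform $Y$ to a round point. Scaling $E$ to zero does not decrease $W$.

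Next we contract $A$. Put $\rho=(K-\dv\omega-|\omega|^2)^{1/2}$. The condition $W>0$ now says that the curvature has norm less than one in the metric $\rho\gamma$. Run the Yang-Mills heat flow for this metric, which exists for all time \cite{Rade}. In two dimensions ${*F}$ obeys the covariant heat equation, so $\sup|{*F}|$ does not increase. Parabolic estimates and Uhlenbeck's compactness theorem \cite{Uhl} show that, along a sequence of times and modulo gauge, the flow converges smoothly to a Yang-Mills connection. We join this connection to the flow by a short segment.

We use the following facts from \cite{AB,FH}. Yang-Mills connections on the sphere correspond to conjugacy classes of homomorphisms $\lambda:U(1)\to G$. The energy is proportional to $|\lambda|^2$. The Morse index is $2\sum(\beta(\lambda)-1)$, summed over the roots with $\beta(\lambda)>0$. The bundle is trivial exactly when $\lambda$ lies in the coroot lattice.

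A non-zero element of the coroot lattice is not minuscule, that is, $\beta(\lambda)\geq2$ for some root. So if our limit is not flat, a small perturbation within $\mathcal S$ lowers its energy, and we restart the flow. The critical energies are discrete, so after finitely many steps we reach a flat connection. We choose the trivialization in which it is zero.

Now we follow \cite{MS}. Write $\gamma=e^{2\varphi}\gamma_0$, with $\gamma_0$ round. Then
\[
e^{2\varphi}W=K_0-\Delta_0\varphi-\dv_0\omega-|\omega|_0^2
\]
is concave in $(\varphi,\omega)$, so it stays positive as $(\varphi,\omega)$ is scaled to zero. A constant rescaling keeps the total area fixed, and Moser's argument gives diffeomorphisms which keep the area form fixed. This completes the path, and we reverse it.

It remains to enforce \eqref{Gauss}. Fix $\gamma$ and $\omega$, let $e$ be a function, and consider the loop
\[
A=A_0+s_1\tau\nu_i+s_2\,e\,\tau'\nu_i,
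\]
where $(s_1,s_2)$ runs around a closed curve based at the origin. By \eqref{Gauss}, $E$ changes by exactly
\[
-e\,|\nu_i|^2\,[\tau,\tau']\oint(s_1ds_2-s_2ds_1).
\]
We have $[\g,\g]=\g$ and $\sum|\nu_i|^2>0$. So finitely many loops produce any change of $E$, with functions $e$ depending linearly on that change. If the curve and the change are small, the loops stay in $\mathcal S$.

Divide the path into short arcs. On each arc solve \eqref{Gauss}, and then correct the small error in $E$ by loops. Reparametrize to make the path smooth and constant near its endpoints. The functions $e$ in the last group of loops give the final assertion.
\end{proof}

\subsection{Slow deformation}

The quantities $\E_{vv}$, $\E_{vA}$ and $\tr\E=\gamma^{AB}\E_{AB}$ do not involve $X_1$. A \emph{reduced subsolution} is a family $(\gamma,\omega,A,E,\thb)$, with the regularity of a subsolution, which satisfies \eqref{Gauss} and
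\begin{equation}\label{reduced}
\E_{vv}>0,\qquad \E_{vv}\tr\E>\gamma^{AB}\E_{vA}\E_{vB}.
\end{equation}
It can be completed to a subsolution with any prescribed final $X_1$. Indeed, put $\E_{AB}=\E_{vA}\E_{vB}/\E_{vv}+P\gamma_{AB}$, where $P>0$ is determined by the trace. Then solve the linear transport equations for $X_1$ backwards.

\begin{lemma}\label{slow}
For each $Y\in\mathcal S$ there is $c>0$ with the following property. Let $\theta_+\in[0,c]$ be a constant and let $\thb_+$ be a smooth function with $|\thb_+|\le c$. Then a reduced subsolution, following the path of Lemma \ref{path}, runs from round data to $(Y,\theta_+,\thb_+)$. Along it, $\thb$ has the sign of $\thb_+$.
\end{lemma}

\begin{proof}
Parametrize the path by $[0,1]$, and let $W\geq4c_0>0$ on it. For small $\eta>0$ and $v\in[e^{-1/\eta},1]$, take the point of the path with parameter $1+\eta\log v$. Multiply its metric by $\varrho(v)^2$, keeping $\omega$, $A$ and $r^2E$, where
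\[
\varrho=1+\eta^{3/2}(\log v-v+1)+\tfrac12\theta_+(v-1).
\]
The Gauss law is preserved. Put $\thb=v\varrho^{-2}\thb_+$ and $c=\min(c_0,\eta^{3/2})$.

We have $\varrho=1+O(\eta^{1/2})$, $\theta=O(\eta^{3/2}/v)$ and $\ddot\varrho=-\eta^{3/2}/v^2$. For small $\eta$ it follows that $W\geq3c_0$, and \eqref{vv}, \eqref{vA} and \eqref{trace} give
\[
v^2\E_{vv}\geq\eta^{3/2},\qquad v\,\E_{vA}=O(\eta),\qquad \tfrac12\tr\E=W+\varrho^{-2}\thb_+\geq c_0 .
\]
So \eqref{reduced} holds for small $\eta$. At the initial sphere $\theta>0$ and $r^2\theta\thb=O(\eta^{3/2})$, so the data there are round.
\end{proof}

\begin{lemma}\label{access}
Suppose that a reduced subsolution begins with a segment given by Lemma \ref{slow}, and that it has $\thb<0$ everywhere if $\thb<0$ at its end. Then its final value, with any $X_1$, is accessible.
\end{lemma}

\begin{proof}
Complete it to a subsolution, solving for $X_1$ backwards, and attach the subsolution of Lemma \ref{vertex} at its start.

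For a nearby final value, adjust $q$, $r$, $\omega$ and $\thb$ near the end using fixed cutoffs. Solve \eqref{Gauss} forwards, and obtain the required final $E$ from the last assertion of Lemma \ref{path}. The inequalities \eqref{reduced} and $\thb<0$ are open. The backward solution for $X_1$ changes slightly, and the last assertion of Lemma \ref{vertex} absorbs the change. Each step depends smoothly on the final value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Normalize $L$ so that $W>0$ on $S$. A boost leaves $Y$ and $\theta=0$ unchanged and makes $\thb$ as small as we like. The data on $S$ are then accessible by Lemmas \ref{slow} and \ref{access}, and Proposition \ref{glue} applies.
\end{proof}

\subsection{Extremal horizons}

\begin{proposition}\label{extremal}
The spheres in Theorem \ref{main3} have accessible data.
\end{proposition}

\begin{proof}
These spheres have $\thb<0$, and accessibility is an open condition among such data. So it suffices to treat the extremal magnetic Reissner-Nordstr\"om solution. In polar coordinates $(\vartheta,\varphi)$, take $\sigma$ round, $\omega=0$, $E=0$, $r=Q\varrho(v)$ and
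\[
A=\psi(v)(t_1d\vartheta+t_2\sin\vartheta\,d\varphi)+t_3\cos\vartheta\,d\varphi .
\]
This is the usual magnetic ansatz, a smooth connection written in a singular gauge. The bundle is trivial because $\psi=1$ is flat. The horizon corresponds to $\psi=0$, $\varrho=1$, $\dot\varrho=0$. The Gauss law holds and $\E_{vA}=0$. With $m=-r^2\thb$, the inequalities \eqref{reduced} become
\begin{equation}\label{spherical}
\ddot\varrho<-2\dot\psi^2/\varrho,\qquad \dot m<r^2W=1-(1-\psi^2)^2/\varrho^2 .
\end{equation}

On $[\frac12,1]$ let $y_0=-\log v$ and $z=2(v-1-\log v)$. Then $\ddot z=2\dot y_0^2$ and $z(1)=\dot z(1)=0$. Also $y_0^2>z$ for $v<1$, since $e^{-t}<1-t+t^2/2$ for $t>0$.

Choose $y$ uniformly close to $y_0$ and constant near both endpoints, with $|\dot y|\le|\dot y_0|$ and $y(1)=0$. Choose $\kappa>1$ close to one. Then $y^2-\kappa z$ is positive at $v=\frac12$, and its integral over $[\frac12,v]$ is positive for every $v\in(\frac12,1]$. Put
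\[
\psi=\delta y,\qquad\varrho=1-\kappa\delta^2z,\qquad m=m_0(\tfrac32-v)+\int_{1/2}^vr^2W\,dv',\qquad m_0>0 .
\]
Here $r^2W=2\delta^2(y^2-\kappa z)+O(\delta^4)$. For small $\delta$, therefore, \eqref{spherical} holds, $m>0$, and $W>0$ at $v=\frac12$.

At $v=\frac12$, boost so that $\theta\le c$, and then choose $m_0$ so small that $|\thb|\le c$. Lemma \ref{slow} provides a preceding segment. At $v=1$ we have the horizon data, up to a boost. Lemma \ref{access} completes the proof.
\end{proof}

\section{The formation of a black hole}\label{s7}

We now prove Theorem \ref{main2}. The proof uses only the conclusion of Theorem \ref{main1}. Together with Propositions \ref{glue} and \ref{extremal}, it therefore also proves Theorem \ref{main3}. The evolution theory we need is local existence, Cauchy stability and propagation of the gauge conditions for \eqref{EYM} in wave and Lorenz gauge \cite{CB}.

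\begin{proof}[Proof of Theorem \ref{main2}]
\emph{An exact solution near the cone.} Normalize $v$ so that $r=v$ near the vertex. Put $t=v+u/2$ and $\varrho=v-u/2$, and regard $(t,\varrho,x)$ as polar coordinates on $\R^{1+3}$. Then $C=\{t=\varrho\le v_S\}$. Continue $C$ slightly beyond $S$ in the target. Extend the pair of Theorem \ref{main1} to a slab $-1\le t\le v_S+\delta$, so that $t$ is a time function and the pair is trivial outside a compact set. Let $\mathcal R$ be its error in \eqref{EYM}. This vanishes to infinite order on $C$, and identically near $p$ and $S$.

In wave and Lorenz gauge relative to this pair, the pair solves the reduced equations with source $\mathcal R$. Let $\beta$ be a cutoff equal to one near zero, and subtract $\mathbf 1_{\{u\le0\}}\beta(u/\varepsilon)\mathcal R$ from the source. This change is smooth and tends to zero in $C^\infty$ with $\varepsilon$. By Cauchy stability, for small $\varepsilon$ we can solve the new equations backwards on the whole slab, with unchanged data at the top.

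By finite speed of propagation, the solution is unchanged inside $C$ and near $S$. So the gauge functions vanish there. They obey a homogeneous wave system wherever the source vanishes. Hence they are supported in the causal past of the remaining source outside $C$, which is a closed set disjoint from $C$. Thus \eqref{EYM} holds near $C$ on the side $u\le0$.

Repeat the argument forwards in time, removing the error near $C$ on the side $u\geq0$. This leaves the side $u\le0$ unchanged. We obtain a smooth solution on a full neighbourhood of $C$. It agrees with the target near $S$ on the side $u\leq0$, which contains $\Se$. Adjoining a neighbourhood of $\Se\setminus S$ in the target, we have a smooth solution near
\[
\Gamma=C\cup\Se\cong\R^3 .
\]

\emph{The initial hypersurface.} For small $\varepsilon>0$, consider the hypersurface
\[
t=(1-\varepsilon)\sqrt{\varrho^2+\varepsilon^2}-2\varepsilon .
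\]
It lies in the past of $C$, at distance $O(\varepsilon)$. There the metric has the form \eqref{gauge} with $f=O(\varepsilon^2)$, and is Minkowskian near the tip, up to errors $O(\varepsilon^\infty)$. So the hypersurface is spacelike. It meets $\Se$ in a sphere close to $S$. Follow it up to this sphere, continue along $\Se$, and round off the corner. This gives a smooth spacelike $\Sigma\cong\R^3$ which coincides with $\Se$ outside a compact set.

The region between $\Sigma$ and $\Gamma$ is compact, and past-directed causal curves can leave it only through $\Sigma$. So this region and a neighbourhood of $\Gamma$ lie in the maximal development $\M$ of $\Sigma$, and $\Gamma$ is an achronal Cauchy hypersurface of $\M$. The hypersurfaces obtained with smaller $\varepsilon$ are also Cauchy, and they exhaust $\Se\setminus S$. By maximality, the future domain of dependence of $\Se\setminus S$ in $\M$ is $\D$. This proves part 1.

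\emph{The black hole region.} We have $C\subset J^-(S)$, so $I^-(C)\subset I^-(S)\subset I^-(\D)$. Hence $I^-(\Gamma)\subset I^-(\D)$ and $\Sigma\subset I^-(\D)$. A timelike curve from $p$ to $\D$, extended to the past, would meet $\Gamma$ both at $p$ and in $\Se\setminus S$. This is impossible, so $J^+(p)$ is disjoint from $I^-(\D)$. Finally, a point of $J^+(\Gamma)$ outside $\D$ lies in $J^+(C)=J^+(p)$. This proves part 2.

\emph{Trapped surfaces.} Assume the hypothesis of part 3, and suppose that $\mathcal T\subset\Sigma$ is a closed trapped surface. We use the classical argument that trapped surfaces are invisible \cite[Proposition 9.2.1]{HE}. The set $J^+(\mathcal T)\cap\Gamma$ is compact and meets $\Se\setminus S$. Consider the outermost leaf that it meets. This leaf touches $\partial J^+(\mathcal T)$ from outside, on a null geodesic normal to $\mathcal T$. Raychaudhuri's equation and comparison at the point of contact give $\theta<0$ for the leaf there, a contradiction.

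\emph{Antitrapped surfaces.} Away from the tip, the spheres $\varrho=\text{const}$ in the inner part of $\Sigma$ are $C^2$-close to the sections of $C$. Near the tip they are close to round Minkowskian spheres. So they have $\thb<0$ for small $\varepsilon$. They can be joined to the given leaves of $\Se$ through spheres $C^2$-close to $S$. Thus $\Sigma$ minus a point is foliated by spheres with $\thb<0$. Any closed surface in $\Sigma$ touches an outermost leaf from the inside, and at that point its ingoing expansion is at most that of the leaf. So its two future expansions cannot both be positive. This proves part 3.
\end{proof}

\section{Concluding Remarks}

When $S$ is strictly stable and $\thb<0$, moving $S$ along $\Lb$ by a small multiple of the principal eigenfunction gives trapped spheres in $\M$. Their formation is stable under perturbation of the data on $\Sigma$. The exact final state is not claimed to be stable: our data are finely tuned, and the coloured black holes are known to be linearly unstable. The results show that no principle of dynamical formation excludes Yang-Mills hair, so a no-hair statement for E-Y-M collapse can hold only for generic data.

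Three questions are left open. First, the Yang-Mills field is our control, so even a Kerr target is formed with the help of matter, and we make no assertion about the vacuum equations. Second, we do not control the distant past of $\Sigma$. It would be interesting to prescribe the collapse from past null infinity, as in \cite{AMY}. Third, we have formed only some of the extremal black holes. Our construction uses the fact that deforming the abelian monopole lowers the magnetic energy by enough to compensate for the smaller area. The third law of Reall \cite{Reall} and the sharp threshold of Lee \cite{Lee}, both proved for other matter models, suggest that some extremal E-Y-M horizons cannot be reached. For any given one, Lemma \ref{access} and Proposition \ref{glue} show that it suffices to solve the inequalities \eqref{reduced}.

\end{document}
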